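\documentclass[a4paper, 11pt, twoside, leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath, amsthm, amssymb, mathrsfs, enumitem, hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{mainthm}{Theorem}
\theoremstyle{remark}
\newtheorem{step}{Step}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Sh}{\mathscr{S}}
\newcommand{\Ad}{\mathscr{A}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\en}{\mathsf{e}}
\renewcommand{\a}{\mathbf{a}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Vg}{\mathrm{vol}_g}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Vortices on a deformable surface]{Ginzburg-Landau vortices on a deformable surface: conical buckling and renormalized energy}
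\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Ginzburg-Landau energy of a tangent field with $p$-fold rotational symmetry on a surface that is free to change its shape. The surface ranges over all immersed spheres of given area in~$\R^3$ and pays a bending energy with modulus~$b>0$. No symmetry or smallness of slope is assumed. We determine the minimal energy up to an error that vanishes with the core size~$\eps$. Almost minimizers converge to a surface with exactly~$2p$ vortices, which minimizes a renormalized energy. If $b<p-1/2$, each vortex buckles the surface into a round cone with an explicit angle, and the coefficient of~$\abs{\log\eps}$ is smaller than on a rigid surface. If $b\geq p-1/2$, all the tangent cones are planes. This establishes, for closed vesicles, the buckling transition predicted in the physics literature. The main tool is an isoperimetric inequality, with sharp exponent, for surfaces that carry a unit field.
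\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let~$M$ be a closed oriented surface in~$\R^3$, with metric~$g$, covariant derivative~$D$, unit normal~$N$ and shape operator~$\Sh=-\d N$. Unless~$M$ is a torus, a unit tangent field on~$M$ must have singular points, the vortices. They can be described through the extrinsic Ginzburg-Landau functional
\begin{equation}\label{rigid}
 u\mapsto\frac12\int_M\Big(\abs{Du}^2+\abs{\Sh u}^2+\frac1{2\eps^2}(1-\abs{u}^2)^2\Big)\Vg .
\end{equation}
When~$M$ is fixed, Ignat \& Jerrard~\cite{IJ} extended to~\eqref{rigid} the theory of Bethuel, Brezis \& H\'elein~\cite{BBH}. The minimal energy is $\pi\abs{\chi(M)}\abs{\log\eps}$ plus a bounded term, which depends on the intrinsic and extrinsic geometry of~$M$. Canevari \& Segatti~\cite{CS1,CS2} studied how this term drives the vortices along the gradient flow. These works describe the action of the geometry on the vortices. The present paper is about the opposite action, which matters as soon as the ordered film is a membrane and not the coating of a rigid particle. We let the surface be an unknown, and we find that even the leading term of the energy may change.

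We fix an integer~$p\geq1$ and let~$T^pM$ be the $p$-th tensor power of the complex line bundle~$TM$. Its sections describe vector fields for~$p=1$, nematic order for~$p=2$ and hexatic order for~$p=6$. Given an immersion $\Phi\colon\Sp^2\to\R^3$, we write~$M$ for~$\Sp^2$ with the induced metric. For a section~$u$ of~$T^pM$ we set
\begin{equation}\label{F}
 F_\eps(\Phi,u):=\frac12\int_M\Big(\abs{Du}^2+\alpha\abs{\Sh u}^2+b\abs{\Sh}^2+\frac1{2\eps^2}(1-\abs{u}^2)^2\Big)\Vg .
\end{equation}
Here~$b>0$ is the bending modulus and~$\alpha\geq0$, with the convention that~$\alpha=0$ if~$p\geq2$. For $p=\alpha=1$ and fixed~$\Phi$ we recover~\eqref{rigid}, up to a constant. By the Gauss-Bonnet theorem, $\int_M\abs{\Sh}^2$ differs by a constant from $\int_M(\operatorname{tr}\Sh)^2$, the usual Willmore-Helfrich energy. We call~$(\Phi,u)$ \emph{admissible} if~$\Phi$ and~$u$ are smooth, $M$ has area~$1$ and~$\abs u\leq1$. The infimum of~$F_\eps$ is always taken over admissible pairs. We write~$F_\eps(\Phi,u;G)$, or~$F_\eps(G)$, for the energy in a set~$G$, and~$F_0$ for the functional without its last term.

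Energies of this type have long been used for ordered membranes and vesicles; see e.g.~\cite{LP,FK,Xing}. Physicists predicted that a positive vortex makes a soft membrane buckle, because curvature at the core screens the elastic field~\cite{SN,PL,DN}. The prediction comes from the following computation, see~\cite{PL,DN}. Take~$\alpha=0$ and a round cone of total angle~$2\pi\beta\leq 2\pi$, carrying a symmetric unit field of degree~$d$. The energy between two parallels of radii~$r_1<r_2$ is $\beta^{-1}f_d(\beta)\log(r_2/r_1)$, where
\begin{equation}\label{fd}
 f_d(\beta):=\pi\big((d-p+p\beta)^2+b\,(1-\beta^2)_+\big).
\end{equation}
For~$d=1$, the minimum of~$f_1(\beta)/\beta$ is attained at~$\beta_*$ and equals~$c_*$, where
\begin{equation}\label{constants}
\begin{gathered}
 b_*:=\min\Big\{b,\,p-\frac12\Big\},\qquad
 \beta_*:=\sqrt{\frac{(p-1)^2+b_*}{p^2-b_*}},\\
 c_*:=2\pi\big((p^2-b_*)\beta_*-p(p-1)\big).
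\end{gathered}
\end{equation}
If $b\geq p-1/2$, then $\beta_*=1$ and~$c_*=\pi$. If $b<p-1/2$, then $\beta_*<1$ and~$c_*<\pi$. For instance, $c_*=2\pi\sqrt{b(1-b)}$ when~$p=1$ and~$b<1/2$. For~$p=6$ the threshold is $b/p^2=11/72$, the known value for five-fold disclinations in a hexatic membrane.

This computation only gives an upper bound. To our knowledge, no matching lower bound was available, even at leading order. The difficulty is that the bending energy of a good competitor diverges like~$\abs{\log\eps}$. The surface could therefore develop an unbounded number of necks, bubbles or wrinkles, and there is no fixed metric in which to run the vortex-ball construction of~\cite{Jerrard,Sandier}. We will show that none of this helps, and we will carry the analysis to the same order as in the rigid case.

To state the results, we describe the limit objects. A \emph{weak conformal immersion} is a conformal map~$\Phi\in W^{2,2}_\loc$ whose conformal factor is locally bounded above and away from zero. In a conformal chart~$(x,y)$ we write
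\[
 g=e^{2\lambda}(\d x^2+\d y^2),\qquad \nu:=e^{-\lambda}\partial_x\Phi,\qquad
 \tau:=e^{-\lambda}\partial_y\Phi,\qquad u=w\,\nu^{\otimes p}.
\]
Regularity and convergence of~$u$ refer to the complex function~$w$. Near a point~$a\in\Sp^2$ we use cylindrical coordinates~$(x,y)=(s,\phi)$, where~$e^{s+i\phi}$ is a stereographic coordinate centred at~$a$. We denote by~$\bar\lambda(s)$ the mean of~$\lambda(s,\cdot)$. The field~$u$ has \emph{degree}~$d$ on the circle~$\{s\}\times\Sp^1$ if~$w(s,\cdot)$ has winding number~$d-p$.

Let~$\Ad$ be the set of triples~$(\Phi,u,\a)$ with the following properties:
\begin{enumerate}[label=(\alph*)]
\item $\a=(a_1,\ldots,a_{2p})$ consists of distinct points of~$\Sp^2$;
\item on the complement of these points, $\Phi$ is a weak conformal immersion of area~$1$ and~$u$ is a $W^{1,2}_\loc$ section with~$\abs u=1$;
\item on almost every small circle around each~$a_i$, the field~$u$ has degree~$1$ and the loop~$(\nu,\tau,N)$ is not contractible in~$SO(3)$.
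\end{enumerate}
The last condition on the frame always holds on the boundary of an immersed disc. Let~$M_s$ be the sphere minus the~$2p$ caps bounded by the circles at level~$s$ around the points~$a_i$. The \emph{renormalized energy} is
\begin{equation}\label{W}
 W(\Phi,u,\a):=\lim_{s\to-\infty}\Big(F_0(\Phi,u;M_s)+c_*\sum_{i=1}^{2p}\bar\lambda_i(s)\Big),
\end{equation}
where~$\bar\lambda_i$ refers to the coordinates at~$a_i$. The limit exists in~$(-\infty,+\infty]$, see Section~\ref{sec:cones}. Unlike in the rigid case, $W$ depends on the shape as well as on the vortices.

\begin{mainthm}\label{th:energy}
The functional~$W$ has a minimizer in~$\Ad$, and there is a constant $\gamma=\gamma(p,b,\alpha)\in\R$ such that
\[
 \inf F_\eps=2p\,c_*\abs{\log\eps}+2p\,\gamma+\min_{\Ad}W+\mathrm{o}(1)\qquad\text{as }\eps\to0 .
\]
\end{mainthm}

\begin{mainthm}\label{th:compact}
Let~$(\Phi_\eps,u_\eps)$, $\eps\to0$, be a sequence of admissible pairs such that
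\begin{equation}\label{hp}
 F_\eps(\Phi_\eps,u_\eps)\leq2p\,c_*\abs{\log\eps}+C_0 .
\end{equation}
Up to a subsequence, reparametrizations and translations, the maps~$\Phi_\eps$ are conformal and the following holds. There are $(\Phi,u,\a)\in\Ad$ and a finite set~$Z$ such that $(\Phi_\eps,u_\eps)\to(\Phi,u)$ weakly in $W^{2,2}_\loc\times W^{1,2}_\loc$ away from $Z\cup\{a_1,\ldots,a_{2p}\}$, and
\begin{equation}\label{liminf}
 \liminf_{\eps\to0}\big(F_\eps(\Phi_\eps,u_\eps)-2p\,c_*\abs{\log\eps}\big)\geq W(\Phi,u,\a)+2p\,\gamma .
\end{equation}
If $F_\eps(\Phi_\eps,u_\eps)-\inf F_\eps\to0$, then~$Z$ is empty, the convergence is strong, and $(\Phi,u,\a)$ minimizes~$W$.
\end{mainthm}

Our third result gives the shape of the limit surface at the vortices. Consider the round cone of total angle~$2\pi\beta_*$ and its symmetric fields,
\[
 \Co(s,\phi):=e^{\beta_*s}\Big(\cos\phi,\,\sin\phi,\,\beta_*^{-1}\sqrt{1-\beta_*^2}\Big),\qquad
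 w_\theta(s,\phi):=e^{i\theta+i(1-p)\phi}.
\]
The map~$\Co$ is conformal, with~$\lambda=\beta_*s$. Set $\Theta:=\R$ if $\alpha(1-\beta_*)=0$, and $\Theta:=\pi\Z$ otherwise. For~$\theta\in\Theta$, the pair~$(\Co,w_\theta)$ has energy~$c_*\beta_*$ per unit length in~$s$.

\begin{mainthm}\label{th:cones}
Let~$(\Phi,u,\a)\in\Ad$ have finite renormalized energy. Then~$\Phi$ extends continuously to each~$a_i$. In the coordinates at~$a_i$, every sequence $s_h\to-\infty$ has a subsequence along which
\[
 e^{-\bar\lambda(s_h)}\big(\Phi(s_h+\cdot,\cdot)-\Phi(a_i)\big)\to O\,\Co,\qquad w(s_h+\cdot,\cdot)\to w_\theta
\]
strongly in $W^{2,2}_\loc(\R\times\Sp^1)$ and $W^{1,2}_\loc(\R\times\Sp^1)$ respectively, for some orthogonal matrix~$O$ and some~$\theta\in\Theta$.
\end{mainthm}

Thus, for $b<p-1/2$, an optimal vesicle has exactly~$2p$ conical tips. In the extrinsic model ($p=1$, $\alpha>0$) the field at each tip points along the generators of the cone. For $b\geq p-1/2$ there is no buckling.

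The lower bound holds for all immersions, while the upper bound $2p\,c_*\abs{\log\eps}+C$ is achieved by embeddings. Hence the leading term, the compactness and the conical shape are the same if self-intersections are forbidden. The sphere is the only topology for which the energy diverges. Indeed, take a torus with a unit field that is parallel on a flat patch, attach there any number of handles of size~$\eps$, and cut off the field around them: the energy stays bounded. We do not address the uniqueness of the tangent cones, the higher regularity of the minimizers of~$W$, or the dynamics.

The proofs rest on the inequality
\begin{equation}\label{iso-intro}
 \abs G\leq C\Per(G)^2\exp\Big(\frac1{2p\,c_*}\int_G\big(\abs{Dv}^2+b\abs{\Sh}^2\big)\Vg\Big),
\end{equation}
valid for any region~$G$ of an immersed sphere that carries a unit section~$v$ of~$T^pM$. Here~$\abs G$ is the area, $\Per(G)$ is the perimeter and~$C$ depends only on~$p$ and~$b$. A sphere with~$2p$ truncated cones shows that the constant in the exponent is sharp. To prove~\eqref{iso-intro} we replace growing balls by the minimizers of a family of perimeter problems. Their Euler-Lagrange inequality compares the energy on each boundary curve with its geodesic curvature, and this is exactly the information that the cone computation needs.

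Several ingredients come from earlier work. Isoperimetric inequalities for the Gauss map were used to bound bending energies by Olbermann~\cite{Olb} and by Kupferman, Maor \& Padilla-Garza~\cite{KMP1,KMP2}, for sheets with a prescribed reference metric. In our problem the metric is free. The averaging over the level sets of~$\abs u$ is due to Sandier~\cite{Sandier}. Away from the vortices we use the theory of conformal immersions with bounded bending energy~\cite{MS,Helein,KL}. For tori, where no vortices appear, a related energy was studied by Mondino \& Rivi\`ere~\cite{MR}.

Section~\ref{sec:cones} deals with the renormalized energy and contains the proof of Theorem~\ref{th:cones}. In Section~\ref{sec:lower} we prove~\eqref{iso-intro} and the lower bound. Compactness is obtained in Section~\ref{sec:compact}, and Theorems~\ref{th:energy} and~\ref{th:compact} are completed in Section~\ref{sec:expansion}. Unless otherwise stated, $C$ and~$c$ are positive constants that depend only on~$p$, $b$, $\alpha$ and~$C_0$.

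\section{The renormalized energy and the optimal cones}\label{sec:cones}

\subsection{The energy of a loop}

The first lemma says that vortices of degree one are the cheapest, even when each vortex may choose its own angle.

\begin{lemma}\label{lem:f}
We have $0<c_*\leq\pi$, $f_1(\beta_*)=c_*\beta_*$ and
\begin{equation}\label{f1}
 f_1(\beta)-c_*\beta\geq c\,(\beta-\beta_*)^2\qquad\text{for all }\beta\in\R .
\end{equation}
There is~$c_0>0$ such that, setting $c_1:=c_*$ and $c_d:=d\,c_*+c_0$ for~$d\geq2$, we have for every integer~$d\geq1$
\begin{equation}\label{fdbound}
 f_d(\beta)\geq c_d\,\beta\quad\text{for all }\beta\in\R,\qquad f_d(\beta)\geq c\,c_d\quad\text{for }\beta\geq-\tfrac12 .
\end{equation}
\end{lemma}

\begin{proof}
The statements on~$f_1$ follow from the identity
\[
 \pi\big((1-p+p\beta)^2+b_*(1-\beta^2)\big)=c_*\beta+\pi(p^2-b_*)(\beta-\beta_*)^2 ,
\]
whose left-hand side is at most~$f_1(\beta)$, with equality at~$\beta_*$ and at~$1$. Let~$d\geq2$. If $\beta=1+x\geq1$, then
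\[
 \frac{f_d(\beta)}\beta\geq\pi\,\frac{d^2+2dpx}{1+x}\geq2\pi d\geq d\,c_*+2\pi .
\]
If~$0<\beta<1$, set $y:=p(1-\beta)$ and $\beta':=1-(1-\beta)/d>\beta$. Then
\[
\begin{split}
 \frac{f_d(\beta)}\beta-d\,\frac{f_1(\beta')}{\beta'}
 &=\pi(d-y)^2\Big(\frac1\beta-\frac1{d\beta'}\Big)+\pi b(1-\beta)\Big(\frac1\beta-\frac1{\beta'}\Big)\\
 &\geq\frac\pi2\Big((d-y)^2+\frac{b\,y^2}{p^2}\Big),
\end{split}
\]
which is bounded away from zero because~$d\geq2$. This gives the first inequality in~\eqref{fdbound}, which is trivial for~$\beta\leq0$. The second one follows from the first if~$\beta\geq1/2$, and from $f_d(\beta)\geq\pi((d-3p/2)_+^2+3b/4)$ if $\abs\beta\leq1/2$.
\end{proof}

An inequality of the following type is obtained in~\cite{KMP1} from Weiner's isoperimetric inequality~\cite{Weiner}. We include a direct argument.

\begin{lemma}\label{lem:frame}
Let~$(\nu,\tau,N)$ be a non-contractible $W^{1,2}$ loop in~$SO(3)$. Let $k:=\nu'\cdot\tau$ and $2\pi\beta:=\int k$. Then $\big(\int\abs{N'}\big)^2\geq4\pi^2(1-\beta^2)$.
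\end{lemma}

\begin{proof}
The angular speed of the frame is $(k^2+\abs{N'}^2)^{1/2}$, and in this metric every non-contractible loop has length at least~$2\pi$. For~$\eta>0$, let $\ell:=\int(\abs{N'}+\eta)$ and $\zeta:=(\abs{N'}+\eta)/\ell$. Rotate~$(\nu,\tau)$ about~$N$ by a periodic angle with derivative $2\pi\beta\zeta-k$. The new loop is homotopic to the old one, and its angular speed is at most $\zeta\,(4\pi^2\beta^2+\ell^2)^{1/2}$. Hence $4\pi^2\leq4\pi^2\beta^2+\ell^2$, and we let~$\eta\to0$.
\end{proof}

For a unit section~$v$ we set
\[
 j:=(Dv,iv),\qquad \en:=\tfrac12\big(\abs j^2+b\abs\Sh^2\big),\qquad E(G):=\int_G\en\,\Vg .
\]
We have $\abs j=\abs{Dv}$, and~$E$ is invariant under dilations of~$\R^3$. Let~$\Gamma$ be a $C^{1,1}$ curve of length~$L$ that bounds a disc in~$M$, with outer conormal~$\nu$, tangent~$\tau=i\nu$ and geodesic curvature~$k$. Set $2\pi\beta:=\int_\Gamma k$. Let~$d$ be the degree of~$v$ on~$\Gamma$, that is, its winding number in a trivialization over the disc. Along~$\Gamma$, the field~$\nu$ makes one full turn with respect to a frame of the disc. This has two consequences: $(\nu,\tau,N)$ is not contractible, and $v=w\,\nu^{\otimes p}$ where~$w$ has winding number~$d-p$. Thus $\int_\Gamma j=2\pi(d-p+p\beta)$. By the Cauchy-Schwarz inequality and Lemma~\ref{lem:frame},
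\begin{equation}\label{loop}
 \int_\Gamma\en\geq\frac1{2L}\bigg(\Big(\int_\Gamma j\Big)^2+b\Big(\int_\Gamma\abs{N'}\Big)^2\bigg)\geq\frac{2\pi}L\,f_d(\beta).
\end{equation}

\subsection{Conformal coordinates}

For a weak conformal immersion we have, in any conformal chart,
\begin{gather}
 \tau\cdot\d\nu=\star\d\lambda,\qquad e^{\lambda}\abs{Du}_g=\abs{\d w+ipw\star\d\lambda},\qquad e^\lambda\abs\Sh_g=\abs{\nabla N},\label{conf1}\\
 -\Delta\lambda=N\cdot\partial_xN\times\partial_yN=\partial_x\nu\cdot\partial_y\tau-\partial_y\nu\cdot\partial_x\tau .\label{conf2}
\end{gather}
The derivatives of the frame~$(\nu,\tau,N)$, and~$e^{-\lambda}\nabla^2\Phi$, are linear in $(\nabla\lambda,\nabla N)$, with coefficients that are polynomial in the frame. We will use two known facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} By Wente's inequality~\cite[Section~3.1]{Helein}, a solution~$\lambda$ of~\eqref{conf2} is locally bounded in terms of~$\norm\lambda_{L^2}$ and of the $W^{1,2}$-norms of~$\nu$ and~$\tau$.
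\item\label{F2} There is~$\eta_0>0$ such that, for a smooth conformal immersion of a disc with $\int\abs{\nabla N}^2\leq\eta_0$, the function~$\lambda$ is the sum of a harmonic function and of a function~$\lambda_0$ with $\norm{\lambda_0}_{L^\infty}+\norm{\nabla\lambda_0}_{L^2}\leq C$. See~\cite{MS} and~\cite[Section~5.1]{Helein}.
\end{enumerate}

\begin{lemma}\label{lem:end}
Let $\lambda,\vartheta\in W^{1,2}_\loc((-\infty,0]\times\Sp^1)$ and~$\beta\in\R$. Assume that $\int e^{2\lambda}<\infty$ and that $X:=\d\vartheta+p\star\d(\lambda-\beta s)$ belongs to~$L^2$. Then~$\d\vartheta$ and $\d(\lambda-\beta s)$ belong to~$L^2$.
\end{lemma}

\begin{proof}
Extend~$X$ by zero to~$\R\times\Sp^1$. By Fourier analysis, $X=\d\vartheta_0+p\star\d\lambda_0$ with $\d\vartheta_0,\d\lambda_0\in L^2$. For~$s<0$, the function $\lambda_1:=\lambda-\beta s-\lambda_0$ is harmonic and has a single-valued conjugate. Hence its mean on circles is constant. Since $\lambda\leq e^{2\lambda}$, the integral of~$(\lambda_1)_+$ on $(s-1,s)\times\Sp^1$ is~$\mathrm{O}(\abs s)$ as~$s\to-\infty$. So is the integral of~$\abs{\lambda_1}$. The Fourier expansion of~$\lambda_1$ then contains no growing mode, and~$\d\lambda_1\in L^2$.
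\end{proof}

Consider now a weak conformal immersion of a half-cylinder and a unit $W^{1,2}_\loc$ section. Assume that, on almost every circle, the section has degree~$d\geq1$ and the frame is not contractible. Set~$\beta(s):=\bar\lambda'(s)$. By~\eqref{conf1}, the mean of $j_\phi:=j(\partial_\phi)$ on a circle is $\bar j_\phi=d-p+p\beta$, and $\int\tau\cdot\partial_\phi\nu\,\d\phi=2\pi\beta$. Therefore
\begin{equation}\label{calib}
 F_0\big((s_1,s_2)\times\Sp^1\big)=c_d\big(\bar\lambda(s_2)-\bar\lambda(s_1)\big)+\int_{s_1}^{s_2}\mathscr D(s)\,\d s,
\end{equation}
where
\begin{equation}\label{deficit}
\begin{split}
 \mathscr D&:=\frac12\int_{\Sp^1}\Big(j_s^2+(j_\phi-\bar j_\phi)^2+b\abs{\partial_sN}^2+\alpha e^{2\lambda}\abs{\Sh u}^2\Big)\d\phi\\
 &\quad+\frac b2\Big(\int_{\Sp^1}\abs{\partial_\phi N}^2\d\phi-2\pi(1-\beta^2)_+\Big)+\big(f_d(\beta)-c_d\beta\big).
\end{split}
\end{equation}
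The three terms in~\eqref{deficit} are non-negative, by Lemmas~\ref{lem:f} and~\ref{lem:frame}. It follows that the limit in~\eqref{W} is monotone, and that~$W$ is finite if and only if~$\mathscr D$ is integrable at each~$a_i$.

\subsection{Proof of Theorem~\ref{th:cones}}

Write $w=e^{i\vartheta+i(1-p)\phi}$ with $\vartheta\in W^{1,2}_\loc$. As~$\mathscr D$ is integrable, \eqref{deficit} and~\eqref{f1} show that $\beta-\beta_*$, $\partial_sN$ and
\[
 j-(1-p+p\beta_*)\,\d\phi=\d\vartheta+p\star\d(\lambda-\beta_*s)
\]
are square integrable near~$s=-\infty$. By Lemma~\ref{lem:end}, so are~$\d\vartheta$ and $\d(\lambda-\beta_*s)$.

Let~$\Phi_h$, $\lambda_h$, $\nu_h$, and so on, denote the objects translated by~$s_h$ and rescaled by~$e^{-\bar\lambda(s_h)}$. Up to a subsequence, $\lambda_h\to\beta_*s$ and $w_h\to w_\theta$ in~$W^{1,2}_\loc$, for some~$\theta\in\R$. The $s$-derivatives of the frames are controlled by $\partial_\phi\lambda_h$ and~$\partial_sN_h$, so they tend to zero in~$L^2_\loc$. The squared angular speed in the direction~$\phi$ is $(\partial_s\lambda_h)^2+\abs{\partial_\phi N_h}^2$. By~\eqref{deficit}, its mean over any $(-T,T)\times\Sp^1$ tends to $\beta_*^2+(1-\beta_*^2)=1$.

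The frames thus converge weakly in~$W^{1,2}_\loc$, along a subsequence, to a loop $(\nu,\tau,N)(\phi)$ whose squared angular speed has mean at most~$1$. This loop is not contractible, because the convergence is uniform on almost every circle, along further subsequences. So it is a shortest non-contractible loop, travelled at unit speed. Consequently the convergence is strong, and the angular velocity is constant in the moving frame. We have $\nu'\cdot\tau=\beta_*$. Since~$\Sh$ is symmetric, $\nu_h\cdot\partial_\phi N_h=\tau_h\cdot\partial_sN_h\to0$. Hence $N'=\pm\sqrt{1-\beta_*^2}\,\tau$. These equations identify~$(\nu,\tau)$ with the frame of~$O\,\Co$, for some orthogonal matrix~$O$.

By~\ref{F1}, the functions~$\lambda_h$ are locally bounded, uniformly in~$h$. Thus $\nabla\Phi_h=e^{\lambda_h}(\nu_h,\tau_h)\to\nabla(O\,\Co)$ strongly in~$W^{1,2}_\loc$. As the sequence~$s_h$ was arbitrary, $\lambda-\bar\lambda$ is bounded near~$s=-\infty$, and $\bar\lambda(s+1)-\bar\lambda(s)\to\beta_*>0$. It follows that~$\Phi$ has a limit at~$a_i$ and that $\abs{\Phi-\Phi(a_i)}\leq Ce^{\bar\lambda}$, with~$C$ depending on~$\Phi$. This identifies the limit of~$\Phi_h$. Finally, if~$\alpha>0$, then~\eqref{deficit} gives $\Sh u=0$ in the limit, that is $(1-\beta_*^2)\sin^2\theta=0$. Hence~$\theta\in\Theta$.\qed

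\section{An isoperimetric inequality and the lower bound}\label{sec:lower}

\subsection{A family of perimeter problems}\label{sec:family}

In this subsection~$M$ is a smooth immersed sphere of arbitrary area. We fix a compact set~$U\subsetneq M$ with smooth boundary and a smooth unit section~$v$ on~$U$. The constants do not depend on~$M$, $U$ or~$v$. Our goal is the precise form of~\eqref{iso-intro}.

\begin{prop}\label{prop:iso}
For every set~$G\subseteq U$ of finite perimeter and positive area,
\begin{equation}\label{iso}
 E(G)\geq p\,c_*\log\frac{\abs G}{\Per(G)^2}-C .
\end{equation}
\end{prop}

For~$\sigma>0$ and a set of finite perimeter~$V\subseteq U$, we define
\[
 P(V):=\Per(V)+(1-\abs V)_+,\qquad J_\sigma(V):=E(V)+\frac{P(V)}\sigma,\qquad m(\sigma):=\min_VJ_\sigma(V).
\]
The perimeter is computed in~$M$. Minimizers exist and form a compact set in~$L^1$, by the direct method. We let~$V_\sigma$ be one of largest area; it may be empty.

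We call \emph{holes} of a connected domain the components of its complement. They are discs, because~$M$ is a sphere. The degrees of~$v$ on their boundaries add up to~$2p$, the Euler number of~$T^pM$. Each boundary curve~$\Gamma$ of~$V_\sigma$ bounds a hole of one component of~$V_\sigma$. We compute~$k$, $\beta(\Gamma)$ and~$d(\Gamma)$ with respect to this hole, and we write~$L(\Gamma)$ for the length.

\begin{lemma}\label{lem:EL}
The set~$V_\sigma$ is a closed domain, bounded by finitely many disjoint Jordan curves of class~$C^{1,1}$, and
\begin{equation}\label{EL}
 \sigma\,\en\leq k+1\qquad\text{a.e. on }\partial V_\sigma .
\end{equation}
\end{lemma}

\begin{proof}
Let~$X$ be a smooth vector field with~$\abs X\leq1$ that coincides with the outer conormal on~$\partial U$. For any~$G\subseteq M$, the divergence theorem gives $\Per(U)\leq\Per(G\cup U)+\norm{\operatorname{div}X}_\infty\abs{G\setminus U}$. We recall the submodularity of the perimeter,
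\begin{equation}\label{submod}
 \Per(G\cap G')+\Per(G\cup G')\leq\Per(G)+\Per(G') .
\end{equation}
It yields $\Per(G\cap U)\leq\Per(G)+\norm{\operatorname{div}X}_\infty\abs{G\setminus U}$. Comparing~$V_\sigma$ with~$G\cap U$, we get
\[
 \Per(V_\sigma)\leq\Per(G)+\Lambda\abs{V_\sigma\triangle G}\qquad\text{for all }G\subseteq M,
\]
with a finite constant~$\Lambda$ whose size is irrelevant. On a surface, the boundary of a set with this property is an embedded $C^1$ curve, by the regularity theory for almost minimizers of the perimeter (see~\cite{Tam} and~\cite[Part~III]{Maggi}, applied in isothermal coordinates). Its distributional curvature is bounded by~$\Lambda$, so the curve is~$C^{1,1}$.

The conormal~$\nu$ points into~$V_\sigma$. If~$Y$ is a smooth field with $Y\cdot\nu>0$ on~$\partial V_\sigma$, its flow maps~$V_\sigma$ into itself for positive times. By minimality,
\[
 0\leq\int_{\partial V_\sigma}\Big(-\en+\frac{k+1}\sigma\Big)\,Y\cdot\nu .
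\]
As~$Y\cdot\nu$ can approximate any positive continuous function, \eqref{EL} follows.
\end{proof}

\begin{lemma}\label{lem:growth}
If $P(V_\sigma)\leq1/2$, then
\begin{equation}\label{count}
 \sum_{d(\Gamma)\geq1}c_{d(\Gamma)}\leq\frac{1+CP(V_\sigma)}\sigma\sum_{d(\Gamma)\geq1}L(\Gamma),
\end{equation}
where the sums run over boundary curves of~$V_\sigma$. Moreover, there is a constant~$C_1$ such that, for all $\sigma\in(0,1]$,
\begin{gather}
 \delta(\sigma):=\frac{P(V_\sigma)}\sigma-2p\,c_*+C_1\sigma\geq0,\label{delta}\\
 m(\sigma)=m(1)+2p\,c_*\abs{\log\sigma}-C_1(1-\sigma)+\int_\sigma^1\delta(r)\,\frac{\d r}r .\label{m}
\end{gather}
\end{lemma}

\begin{proof}
We integrate~\eqref{EL} on a boundary curve and apply~\eqref{loop}:
\begin{equation}\label{ELint}
 \frac{2\pi\sigma}L\,f_d(\beta)\leq2\pi\beta+L .
\end{equation}
If~$L\leq1/2$, this forces~$\beta\geq-1/2$. If also~$d\geq1$, we divide by~$f_d(\beta)$ and use both inequalities in~\eqref{fdbound} to obtain $\sigma c_d\leq L(1+CL)$. Summing gives~\eqref{count}.

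Let~$P:=P(V_\sigma)$. In proving~\eqref{delta} we may assume $P<2p\,c_*\sigma$. If~$P>1/2$, then~$\sigma\geq c$ and it is enough to take~$C_1$ large. If~$P\leq1/2$, then~$V_\sigma$ is not empty, so the positive degrees add up to at least~$2p$. In this case~\eqref{count} gives $2p\,c_*\sigma\leq P+CP^2\leq P+C\sigma^2$.

Finally, $m$ is a concave function of~$1/\sigma$, being a minimum of affine functions. At its points of differentiability, the derivative with respect to~$1/\sigma$ equals~$P(V_\sigma)$. Integrating, we obtain~\eqref{m}.
\end{proof}

Since~$m\geq0$, we deduce that
\begin{equation}\label{mlower}
 m(\sigma)\geq2p\,c_*\log\frac1\sigma-C_1\qquad\text{for all }\sigma>0 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:iso}]
Both sides of~\eqref{iso} are invariant under dilations, so we may assume~$\abs G=1$. For $\sigma:=\Per(G)$ we have $E(G)+1=J_\sigma(G)\geq m(\sigma)$, and we conclude by~\eqref{mlower}.
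\end{proof}

\subsection{The lower bound for the Ginzburg-Landau energy}

From now on~$\eps\leq1/8$. Given an admissible pair, we set $\rho:=\abs u$, and we define~$\en$ and~$E$ using $v:=u/\rho$.

\begin{prop}\label{prop:lower}
Every admissible pair satisfies $F_\eps(\Phi,u)\geq2p\,c_*\abs{\log\eps}-C$. If it also satisfies~\eqref{hp}, then there is a regular value $t\in(1/2,3/4)$ of~$\rho$ such that, for $U:=\{\rho\geq t\}$,
\begin{gather}
 \big|E(U)-2p\,c_*\abs{\log\eps}\big|\leq C,\qquad\Per(U)\leq C\eps,\qquad\abs{M\setminus U}\leq C\eps^2,\label{U}\\
 F_\eps(G)\leq E(G\cap U)+C\qquad\text{for every Borel set }G\subseteq M .\label{FvsE}
\end{gather}
\end{prop}

\begin{proof}
For~$0<t<1$, let $U_t:=\{\rho\geq t\}$. This is a proper subset of~$M$, since~$u$ has a zero, and it is smooth for almost every~$t$. Define
\[
 \mathscr M:=\int_M\Big(\frac{\abs{\d\rho}^2}2+\frac{(1-\rho^2)^2}{4\eps^2}\Big),\qquad
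 \mathscr B:=\frac12\int_M\big(b(1-\rho^2)\abs\Sh^2+\alpha\abs{\Sh u}^2\big).
\]
As $\abs{Du}^2=\abs{\d\rho}^2+\rho^2\abs j^2$, we have
\[
 F_\eps=\int_{\{\rho>0\}}\rho^2\en+\mathscr M+\mathscr B=\int_0^1E(U_t)\,2t\,\d t+\mathscr M+\mathscr B .
\]
By the coarea formula,
\begin{equation}\label{coarea}
 \int_0^1(1-t^2)P(U_t)\,\d t\leq\int_M\big((1-\rho^2)\abs{\d\rho}+(1-\rho^2)^2\big)\leq(\sqrt2\,\eps+4\eps^2)\mathscr M\leq2\eps\mathscr M .
\end{equation}
Set $\sigma_t:=8\eps/(1-t^2)$. By~\eqref{mlower}, applied with~$U_t$ in place of~$U$,
\[
 q(t):=J_{\sigma_t}(U_t)-2p\,c_*\log\frac1{\sigma_t}+C_1\geq0 .
\]
By~\eqref{coarea} we have $\int_0^1\sigma_t^{-1}P(U_t)\,2t\,\d t\leq\mathscr M/2$. Since~$\log(1-t^2)$ is integrable,
\[
 F_\eps\geq2p\,c_*\abs{\log\eps}-C+\int_0^1q(t)\,2t\,\d t+\frac{\mathscr M}2+\mathscr B .
\]
This proves the lower bound.

Under~\eqref{hp}, the last three terms are bounded. Using~\eqref{coarea} again, we choose a regular value $t\in(1/2,3/4)$ with $q(t)\leq C$ and $P(U_t)\leq C\eps$. Together with~$\mathscr M\leq C$, this gives~\eqref{U}. For almost every~$t'<t$ we have
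\[
 E(U_{t'}\setminus U)\leq J_{\sigma_{t'}}(U_{t'})-E(U)\leq q(t')+C .
\]
Integration against~$2t'\,\d t'$ shows that $\int_{\{0<\rho<t\}}\rho^2\en\leq C$. As~$\mathscr M$ and~$\mathscr B$ are bounded, \eqref{FvsE} follows.
\end{proof}

The matching upper bound is elementary.

\begin{lemma}\label{lem:upper}
We have $\inf F_\eps\leq2p\,c_*\abs{\log\eps}+C$, even among embeddings.
\end{lemma}

\begin{proof}
Take a smooth embedded sphere with~$2p$ flat patches. Replace each patch by a rotationally symmetric graph that coincides with the cone~$\Co$ near its vertex. On the complement of the vertices, choose a smooth unit section that is given by~$w_0$ near each vertex. This is possible because the degrees add up to~$2p$. Now round off each tip at scale~$\eps$, and cut off the section there. The tips have bounded energy, by scaling, and each cone contributes $c_*\abs{\log\eps}+\mathrm O(1)$. A dilation by a bounded factor normalizes the area and changes only the potential term, which is bounded.
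\end{proof}

\section{Compactness}\label{sec:compact}

The aim of this section is the following result.

\begin{prop}\label{prop:compact}
Let~$(\Phi_\eps,u_\eps)$ be as in Theorem~\ref{th:compact}. Up to a subsequence, reparametrizations and translations, the maps~$\Phi_\eps$ are conformal and there are $(\Phi,u,\a)\in\Ad$ with~$W(\Phi,u,\a)<\infty$, a finite measure~$\mu\geq0$ on $\Sp^2\setminus\{a_1,\ldots,a_{2p}\}$ and a finite set~$Z$ of atoms of~$\mu$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\Phi_\eps\to\Phi$ weakly in~$W^{2,2}_\loc$, and $\lambda_\eps\to\lambda$, $u_\eps\to u$ weakly in~$W^{1,2}_\loc$, away from $Z\cup\{a_1,\ldots,a_{2p}\}$;
\item $F_\eps(\Phi_\eps,u_\eps;\cdot)\to F_0(\Phi,u;\cdot)+\mu$ weakly as Radon measures on $\Sp^2\setminus\{a_1,\ldots,a_{2p}\}$.
\end{enumerate}
\end{prop}

\subsection{The vortex discs}

We work at fixed small~$\eps$ and often omit it from the notation. Let~$U$ be given by Proposition~\ref{prop:lower}, and let~$V_\sigma$ be the sets of Section~\ref{sec:family}. Since $m(20\eps)\leq J_{20\eps}(U)\leq2p\,c_*\abs{\log\eps}+C$, formula~\eqref{m} gives
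\begin{equation}\label{deltaint}
 \int_{20\eps}^1\delta(r)\,\frac{\d r}r\leq C,\qquad\big|m(\sigma)-2p\,c_*\abs{\log\sigma}\big|\leq C\quad\text{for }20\eps\leq\sigma\leq1 .
\end{equation}
The sets~$V_\sigma$ are nested: $V_\sigma\subseteq V_{\sigma'}$ if~$\sigma'<\sigma$. To see this, compare~$V_\sigma$ with $V_\sigma\cap V_{\sigma'}$ in~$\sigma J_\sigma$, compare~$V_{\sigma'}$ with $V_\sigma\cup V_{\sigma'}$ in~$\sigma'J_{\sigma'}$, and add the two inequalities. Since $P(V)=\Per(V)+\abs{M\setminus V}$, we obtain from~\eqref{submod} that $(\sigma-\sigma')E(V_\sigma\setminus V_{\sigma'})\leq0$. So all these inequalities are equalities, and $V_\sigma\cup V_{\sigma'}$ minimizes~$J_{\sigma'}$. The inclusion follows because~$V_{\sigma'}$ has largest area.

\begin{lemma}\label{lem:discs}
There is a constant~$R>1$ with the following property. Let~$n_\eps$ be the largest integer such that $R^{-n_\eps-1}\geq20\eps$. For $1\leq n\leq n_\eps$ there is $\sigma_n\in(R^{-n-1},R^{-n})$ such that $V_n:=V_{\sigma_n}$ is connected, $\abs{V_n}\geq1/2$, and:
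\begin{enumerate}[label=(\roman*)]
\item exactly~$2p$ holes $D_n^1,\ldots,D_n^{2p}$ of~$V_n$ have degree~$1$, the others have degree~$0$, and $D_{n+1}^i\subseteq D_n^i$;
\item $\big|E(V_n)-2p\,c_*\abs{\log\sigma_n}\big|\leq C$, \ $\Per(V_n)\leq C\sigma_n$ \ and \ $\abs{M\setminus V_n}\leq C\sigma_n^2$;
\item if~$D_n$ is the union of the holes of degree~$1$ and~$H_n$ is the union of the others, then $\int_{\partial D_n}\abs k\leq C$, \ $F_\eps(H_n)\leq C$ and
\begin{equation}\label{outside}
 F_\eps(M\setminus D_n)\leq2p\,c_*\abs{\log\sigma_n}+C .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{deltaint}, we can choose~$\sigma_n$ so that $\sum_n\delta(\sigma_n)\leq C/\log R$. For~$R$ large, \eqref{delta} gives $P(V_n)\leq(2p\,c_*+\delta(\sigma_n))\sigma_n\leq1/2$. Then~\eqref{count} yields
\begin{equation}\label{count2}
 \sum_{d(\Gamma)\geq1}c_{d(\Gamma)}+\frac1{\sigma_n}\Big(P(V_n)-\sum_{d(\Gamma)\geq1}L(\Gamma)\Big)\leq2p\,c_*+\delta_n,
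\end{equation}
where $\delta_n:=\delta(\sigma_n)+C\sigma_n$. We fix~$R$ so large that $\sum_n\delta_n<\min\{c_0,c_*\}$. From now on, constants may depend on~$R$.

Each component of~$V_n$ contributes at least~$2p\,c_*$ to the first sum in~\eqref{count2}. A hole of degree at least~$2$ adds~$c_0$, and a hole of negative degree forces a further contribution of at least~$c_*$. Hence~$V_n$ is connected, with~$2p$ holes of degree~$1$ and all the others of degree~$0$. The degree of a hole of~$V_n$ is the sum of the degrees of the holes of~$V_{n+1}$ that it contains. This proves~(i), after relabelling.

The first two estimates in~(ii) follow from~\eqref{deltaint} and $P(V_n)\leq C\sigma_n$. Together with~\eqref{U}, they show that the sets $V_{l+1}\setminus V_l$ and $U\setminus V_{n_\eps}$ have bounded energy~$E$, and perimeters at most~$C\sigma_l$ and~$C\eps$ respectively. By Proposition~\ref{prop:iso}, their areas are at most~$C\sigma_l^2$ and~$C\eps^2$. Summing over~$l\geq n$ and using~\eqref{U}, we complete the proof of~(ii).

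On~$\partial D_n^i$, inequality~\eqref{ELint} gives $f_1(\beta)\leq C(\abs\beta+1)$. So~$\beta$ is bounded, by~\eqref{f1}. As~$k\geq-1$ by~\eqref{EL}, we get $\int_{\partial D_n}\abs k\leq C$. Next, \eqref{count2} implies $\Per(H_l)+\abs{H_l}\leq\delta_l\sigma_l$. Comparing~$V_{l+1}$ with $V_{l+1}\setminus H_l$, we find
\[
 E(V_{l+1}\cap H_l)\leq\frac{\Per(H_l)+\abs{H_l}}{\sigma_{l+1}}\leq R^2\delta_l .
\]
By~(i), every point of $H_n\cap V_{n_\eps}$ belongs to $V_{l+1}\cap H_l$ for some~$l\geq n$. Therefore $E(H_n\cap V_{n_\eps})\leq C$. Since $E(U\setminus V_{n_\eps})\leq C$, the rest of~(iii) follows from~\eqref{FvsE} and~(ii).
\end{proof}

The next lemma says that~$M$ has no thin necks and that the discs~$D_n^i$ have small capacity.

\begin{lemma}\label{lem:geometry}
Every set~$G\subseteq M$ of finite perimeter satisfies
\begin{equation}\label{isoM}
 \min\{\abs G,\,1-\abs G\}\leq C\,(\Per(G)+\eps)^2 .
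\end{equation}
For every~$\eta>0$ there is a constant~$C_\eta$ such that, for each~$n\leq n_\eps$, there is a Lipschitz function $\chi\colon M\to[0,1]$ with
\begin{equation}\label{chi}
 \chi=1\ \text{on }D_n,\qquad\int_M\abs{\d\chi}^2\leq\eta,\qquad\abs{\{\chi>0\}}\leq C_\eta\sigma_n^2 .
\end{equation}
\end{lemma}

\begin{proof}
For~\eqref{isoM} we may assume $\Per(G)\leq1/R$. Choose~$n$ such that~$\sigma_n$ is comparable to $\Per(G)+\eps$. Apply~\eqref{iso} to $V_n\cap G$ and to $V_n\setminus G$, add the results, and use Lemma~\ref{lem:discs}(ii). This gives $\abs{V_n\cap G}\abs{V_n\setminus G}\leq C\sigma_n^2$. As $\abs{V_n}\geq1/2$ and $\abs{M\setminus V_n}\leq C\sigma_n^2$, \eqref{isoM} follows.

Let $G_r:=\{\dist_g(\cdot,D_n)<r\}$ and $\ell(r):=\Per(G_r)$. Denote the Gauss curvature by~$\kappa$. The normal exponential map of~$\partial D_n$ is Lipschitz. For almost every $x\in\partial D_n$, its Jacobian~$Y(x,r)$ solves $Y''=-\kappa Y$ with $Y(x,0)=1$, $Y'(x,0)=k(x)$. Thus
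\[
 \abs{Y(x,r)}\leq1+r\abs{k(x)}+r\int_0^r\abs\kappa\abs Y .
\]
We integrate over those~$x$ whose normal geodesic is still minimizing beyond time~$r$. By the area and coarea formulae, for almost every~$r$,
\begin{equation}\label{jacobi}
 \ell(r)\leq\Per(D_n)+r\int_{\partial D_n}\abs k+r\int_{G_r\setminus D_n}\abs\kappa
 \leq C\sigma_n+Cr\big(1+E(G_r\cap V_n)\big).
\end{equation}
Here we used Lemma~\ref{lem:discs} and $2\abs\kappa\leq\abs\Sh^2$. As long as $\abs{G_r}\leq1/4$, inequality~\eqref{iso} for $V_n\setminus G_r$ gives
\[
 E(G_r\cap V_n)=E(V_n)-E(V_n\setminus G_r)\leq2p\,c_*\log\big(1+\ell(r)/\sigma_n\big)+C .
\]
Inserting this in~\eqref{jacobi} and solving for~$\ell$, we obtain
\begin{equation}\label{ellbound}
 \ell(y\sigma_n)\leq C\sigma_n(1+y)\log(2+y)\qquad\text{for a.e. }y>0\text{ such that }\abs{G_{y\sigma_n}}\leq1/4 .
\end{equation}
The integral of $1/((1+y)\log(2+y))$ diverges at infinity. Hence there is a Lipschitz function $\chi_0\colon[0,\infty)\to[0,1]$, supported in some interval~$[0,\Lambda]$, with $\chi_0(0)=1$ and $C\int(\chi_0')^2(1+y)\log(2+y)\,\d y\leq\eta$. If~$\sigma_n$ is small in terms of~$\Lambda$, then~\eqref{ellbound} and the continuity of $r\mapsto\abs{G_r}$ give $\abs{G_{\Lambda\sigma_n}}\leq C_\eta\sigma_n^2<1/4$. In this case $\chi:=\chi_0(\dist_g(\cdot,D_n)/\sigma_n)$ satisfies~\eqref{chi}. Otherwise we take~$\chi\equiv1$.
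\end{proof}

\subsection{The choice of a conformal parametrization}

By the uniformization theorem and Hersch's lemma~\cite{Hersch}, we may assume that~$\Phi_\eps$ is conformal on the round sphere and that $\int_{\Sp^2}z\,\Vg(z)=0$. Caps~$B_r(z)$, distances and diameters will now refer to the round metric, while~$\abs{\,\cdot\,}$ and~$\Per$ still refer to~$g$. The normalization implies $\abs{B_r(z)}<3/4$ for $r\leq\pi/3$. So~\eqref{isoM} becomes
\begin{equation}\label{caps}
 \abs{B_r(z)}\leq C\,(\Per(B_r(z))+\eps)^2\qquad\text{for }r\leq\pi/3 .
\end{equation}
By the Cauchy-Schwarz inequality, for any Borel set of radii~$I$,
\begin{equation}\label{lengtharea}
 \int_I\Per(B_r(z))^2\,\frac{\d r}r\leq2\pi\,\Big|\bigcup_{r\in I}\partial B_r(z)\Big| .
\end{equation}
Taking $I=(r,1)$ and using~\eqref{caps}, we see that the area does not concentrate:
\begin{equation}\label{noatoms}
 \abs{B_r(z)}\leq\frac C{\abs{\log r}}+C\eps^2\qquad\text{for }r<1 .
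\end{equation}

\begin{lemma}\label{lem:circle}
Let $A\geq1$, $0<\varrho\leq\pi/6$ and $z\in\Sp^2$. Suppose that some~$D_n^i$ meets~$B_{A\varrho}(z)$ and has diameter at least~$\varrho/A$. Then $\Per(B_r(z))\leq C_A\sigma_n$ for some $r\in(\varrho,2\varrho)$.
\end{lemma}

\begin{proof}
Let~$\chi$ be as in~\eqref{chi}, and recall that its Dirichlet integral is conformally invariant. Take $z'\in D_n^i\cap B_{A\varrho}(z)$. Every circle around~$z'$ of radius less than~$\varrho/(2A)$ contains a point where~$\chi=1$. So the round mean of~$(1-\chi)^2$ on $B_{\varrho/(2A)}(z')$ is at most~$C\eta$. By the Poincar\'e inequality, its mean on $B_{(A+2)\varrho}(z)$ is at most~$C_A\eta$. The Sobolev inequality on circles then gives
\[
 \int_\varrho^{2\varrho}\max_{\partial B_r(z)}(1-\chi)^2\,\d r\leq C_A\varrho\,\eta .
\]
If~$\eta$ is small in terms of~$A$, then $\partial B_r(z)\subseteq\{\chi>0\}$ for at least half of the radii in~$(\varrho,2\varrho)$. We conclude by~\eqref{lengtharea} and~\eqref{chi}.
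\end{proof}

As a consequence,
\begin{equation}\label{diam}
 \operatorname{diam}D_n^i\to0\quad\text{as }n\to\infty,\ \text{uniformly in }\eps .
\end{equation}
Indeed, suppose that the diameter is at least~$\varrho_0>0$. Lemma~\ref{lem:circle} applies with $\varrho=\pi/6$, any~$z$, and~$A$ depending only on~$\varrho_0$. By~\eqref{caps}, every cap of radius~$\pi/6$ has area at most~$C_A\sigma_n^2$. A fixed number of such caps covers the sphere, so~$\sigma_n$ is bounded from below in terms of~$\varrho_0$.

\subsection{Proof of Proposition~\ref{prop:compact}}

We extract subsequences without further mention.

\setcounter{step}{0}
\begin{step}[The limit surface]
For every~$n$ and~$i$, the closures of~$D_n^i$ converge in the Hausdorff distance, as~$\eps\to0$, to a compact set~$K_n^i$. By~\eqref{diam}, these sets decrease to a point~$a_i$ as~$n\to\infty$. Let $\Sigma:=\{a_1,\ldots,a_{2p}\}$; at this stage some of the points may coincide. By~\eqref{outside}, the energy measures converge to a Radon measure~$\bar\mu$ on $\Sp^2\setminus\Sigma$. Let~$Z$ be the set of its atoms of mass at least~$b\eta_0/2$. It is discrete in~$\Sp^2\setminus\Sigma$, so $\Omega:=\Sp^2\setminus(\Sigma\cup Z)$ is open and connected.

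Near each point of~$\Omega$ we can apply~\ref{F2}. The harmonic part of~$\lambda_\eps$ is locally bounded from above, because the area is bounded. By Harnack's inequality, either~$\lambda_\eps$ is locally bounded in $L^\infty\cap W^{1,2}$ on~$\Omega$, or it tends to~$-\infty$ locally uniformly on~$\Omega$. By~\eqref{noatoms}, the limit of the area measures is a probability measure without atoms. It does not charge the countable set~$\Sigma\cup Z$, so the first alternative holds.

By~\eqref{conf1}, after translations, $\Phi_\eps$ is bounded in $W^{2,2}_\loc(\Omega)$, and the frames and~$w_\eps$ are bounded in $W^{1,2}_\loc(\Omega)$. The weak limits are a weak conformal immersion~$\Phi$ of area~$1$ and a unit section~$u$. By lower semicontinuity, $\mu:=\bar\mu-F_0(\Phi,u;\cdot)$ is a non-negative measure on $\Sp^2\setminus\Sigma$.
\end{step}

\begin{step}[Degrees]
Fix~$z\in\Sp^2$ and a compact annulus around~$z$ contained in~$\Omega$. There, the metrics~$g_\eps$ are uniformly comparable to the round one. By Lemma~\ref{lem:discs}(ii), the circles $\partial B_r(z)$ of this annulus lie in~$V_{n_\eps}$, except for a set of radii of measure~$\mathrm O(\eps)$. On such a circle, for small~$\eps$, the degree of~$u_\eps$ is the number of indices~$i$ with $a_i\in B_r(z)$, and the frame is not contractible. For almost every~$r$, the sections and the frames converge uniformly on $\partial B_r(z)$ along a subsequence, by Fubini's theorem. So both properties pass to the limit. In particular, $u$ has degree~$0$ around the points of~$Z$, and degree $d(a):=\#\{i\colon a_i=a\}$ around~$a\in\Sigma$.
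\end{step}

\begin{step}[The points of~$Z$ are removable]
Near~$z\in Z$ the energy~$F_0$ is finite. In cylindrical coordinates $w=e^{i\vartheta-ip\phi}$ and $j=\d\vartheta+p\star\d(\lambda-s)$. By Lemma~\ref{lem:end}, $\d\vartheta$ and~$\d(\lambda-s)$ are in~$L^2$. In the planar coordinate~$e^{s+i\phi}$, the metric has conformal factor~$e^{\lambda-s}$ and the section has component~$e^{i\vartheta}$. Hence the section and the planar frame are of class~$W^{1,2}$ across~$z$, and~\eqref{conf1}, \eqref{conf2} hold across~$z$. By~\ref{F1}, $\lambda-s$ is bounded near~$z$. Thus~$\Phi$ is a weak conformal immersion on $\Sp^2\setminus\Sigma$.
\end{step}

\begin{step}[The vortices are distinct and~$W$ is finite]
Fix~$a\in\Sigma$ and use cylindrical coordinates at~$a$. We claim that there are $s_n(a)\to-\infty$ such that, for large~$n$,
\begin{equation}\label{sn}
 \bigcup_{i\colon a_i=a}K_n^i\subseteq\{s<s_n(a)\}\cup\{a\},\qquad\bar\lambda(s_n(a))\leq-n\log R+C .
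\end{equation}
Let~$r_n$ be the largest distance from~$a$ to a point of this union. If~$r_n=0$, the claim follows from Jensen's inequality, since the area is finite. If~$r_n>0$, we apply Lemma~\ref{lem:circle} with $z=a$, $\varrho=2r_n$ and~$A=4$. For small~$\eps$, it gives a circle with radius in $(2r_n,4r_n)$ and $g_\eps$-length at most~$CR^{-n}$. On this circle $\bar\lambda_\eps\leq-n\log R+C$, by Jensen's inequality. By~\eqref{conf2}, $\bar\lambda_\eps''$ is locally bounded in~$L^1$. As $\bar\lambda_\eps\to\bar\lambda$ almost everywhere, the convergence is locally uniform, and~\eqref{sn} follows.

Fix~$s_0$ so that the caps $\{s\leq s_0\}$ around the points of~$\Sigma$ are disjoint. For fixed large~$n$ and small~$\eps$, the annuli $A_n(a):=\{s_n(a)<s<s_0\}$ do not meet~$D_n$. By~\eqref{outside},
\[
 \sum_{a\in\Sigma}\bar\mu(A_n(a))\leq2p\,c_*\,n\log R+C .
\]
Now we use~\eqref{calib} and~\eqref{sn}:
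\[
 \sum_{a\in\Sigma}\Big(c_{d(a)}\,n\log R+\int_{s_n(a)}^{s_0}\mathscr D\,\d s+\mu(A_n(a))\Big)\leq2p\,c_*\,n\log R+C',
\]
with~$C'$ independent of~$n$. Since $\sum_ad(a)=2p$ and $c_d>d\,c_*$ for~$d\geq2$, letting~$n\to\infty$ shows that $d(a)=1$ for all~$a$. It also shows that~$\mathscr D$ is integrable and that~$\mu$ is finite. Hence $(\Phi,u,\a)\in\Ad$, its renormalized energy is finite, and~$Z$ is finite.\qed
\end{step}

\section{The energy expansion}\label{sec:expansion}

\subsection{Approximation and gluing}

We need three technical lemmas. In the first two, the immersions need not be conformal, and the component~$w$ of a section refers to the unit vector $\partial_x\Phi/\abs{\partial_x\Phi}$. We call~$\Phi$ \emph{non-degenerate} if~$\d\Phi$ takes its values, almost everywhere, in a compact set of injective linear maps. Apart from the potential, the energy density is a quadratic polynomial in $(\nabla^2\Phi,\nabla w)$, with coefficients that are continuous in $(\nabla\Phi,w)$. So this part of the energy is continuous under strong $W^{2,2}\times W^{1,2}$ convergence, along uniformly non-degenerate sequences with~$\abs w\leq1$.

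\begin{lemma}\label{lem:smooth}
Let~$\Phi\in W^{2,2}$ be a non-degenerate map from the sphere or the closed disc to~$\R^3$. Let~$u$ be a $W^{1,2}$ section with~$\abs u\leq1$. In the case of the disc, assume that both are smooth near the boundary. Then, for fixed~$\eps$, there are smooth immersions and smooth sections bounded by~$1$, equal to~$(\Phi,u)$ near the boundary, whose energies and areas converge to those of~$(\Phi,u)$.
\end{lemma}

\begin{proof}
Identify the Hermitian bundles of different metrics with a fixed one, by means of the positive symmetric isometry between the tangent planes. Mollify~$\Phi$ and~$u$, using a partition of unity. By the Poincar\'e inequality, as in~\cite{SU}, the mean oscillation of $\nabla\Phi\in W^{1,2}$ on discs of radius~$r$ tends to zero uniformly as~$r\to0$. So the mollified gradients are uniformly close to the essential range of~$\nabla\Phi$, and the approximations are uniformly non-degenerate. They converge strongly, which implies the claim.
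\end{proof}

Let $Q_T:=(-T,T)\times\Sp^1$. The next construction is in the spirit of the replacement along a good curve in~\cite{Simon}.

\begin{lemma}\label{lem:glue}
Let~$\theta\in\Theta$, and let $(\Phi_h,w_h)\to(\Co,w_\theta)$ strongly in $W^{2,2}(Q_1)\times W^{1,2}(Q_1)$. Assume that the~$\Phi_h$ are uniformly non-degenerate, $\abs{w_h}\leq1$, and $\eps_h^{-2}\int_{Q_1}(1-\abs{w_h}^2)^2\to0$. Choose one end of~$Q_1$. For large~$h$ there are pairs $(\tilde\Phi_h,\tilde w_h)$ with the same properties, which coincide with $(\Phi_h,w_h)$ near the chosen end and with $(\Co,w_\theta)$ near the other end. If $\abs{w_h}=1$, then $\abs{\tilde w_h}=1$. In particular, both pairs have energy $F_{\eps_h}(Q_1)=2c_*\beta_*+\mathrm o(1)$.
\end{lemma}

\begin{proof}
By Fubini's theorem there is $\bar s_h\in(-1/4,1/4)$ with the following properties. On the circle $\{s=\bar s_h\}$, the traces of $\Phi_h-\Co$, $\partial_s(\Phi_h-\Co)$ and $w_h-w_\theta$ tend to zero in $H^2$, $H^1$ and~$H^1$ respectively. Moreover, the integral of $\eps_h^{-2}(1-\abs{w_h}^2)^2$ on this circle tends to zero.

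By the trace theorem, the first two traces are the Cauchy data of a map~$\Psi_h$, supported in $\{\abs s\leq1/2\}$, that tends to zero in $H^{5/2}(Q_1)\subseteq C^1\cap W^{2,2}$. On the circle we write $w_h=\rho_he^{i\vartheta_h}w_\theta$, where $\rho_h\to1$ and $\vartheta_h\to0$ in~$H^1(\Sp^1)$. Let $\zeta(s)\in[0,1]$ be a cut-off function, equal to~$1$ for $\abs s\leq1/4$ and to~$0$ for $\abs s\geq1/2$. We keep $(\Phi_h,w_h)$ on the chosen side of the circle. On the other side we set
\[
 \tilde\Phi_h:=\Co+\Psi_h,\qquad\tilde w_h:=\big(1+\zeta(\rho_h-1)\big)e^{i\zeta\vartheta_h}w_\theta .
\]
Since $1-\abs{\tilde w_h}^2\leq1-\rho_h^2$ there, all the properties follow.
\end{proof}

\begin{lemma}\label{lem:strong}
Let~$\Phi_h$ be smooth conformal immersions of an open set~$\Omega$, with sections $\abs{u_h}\leq1$. Let~$\Phi$ be a weak conformal immersion, with a unit section~$u$. Assume that $(\Phi_h,\nabla\Phi_h,\lambda_h,w_h)\to(\Phi,\nabla\Phi,\lambda,w)$ in~$L^2_\loc$ and that
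\[
 \limsup_{h\to\infty}F_{\eps_h}(\Phi_h,u_h;\Omega)\leq F_0(\Phi,u;\Omega)<\infty .
\]
Then~$\lambda_h$ is locally bounded, $(\Phi_h,w_h)\to(\Phi,w)$ strongly in $W^{2,2}_\loc\times W^{1,2}_\loc$, and the potential term tends to zero.
\end{lemma}

\begin{proof}
We argue along subsequences. By~\ref{F2} and the $L^2$-convergence, $\lambda_h$ is locally bounded in $L^\infty\cap W^{1,2}$ away from the finitely many points where~$\abs{\nabla N_h}^2$ concentrates. Hence each term of the energy is lower semicontinuous. By assumption, each term must then converge. So the potential term tends to zero, while~$\nabla N_h$ and $\d w_h+ipw_h\star\d\lambda_h$ converge strongly in~$L^2$. In particular there are no concentration points.

By~\eqref{conf2}, $\Delta\lambda_h\to\Delta\lambda$ in~$L^1$. We test this relation with $\zeta(\lambda_h-\lambda)$, where~$\zeta$ is a cut-off function. As these test functions are uniformly bounded, we get $\nabla\lambda_h\to\nabla\lambda$ in~$L^2_\loc$. The convergence of~$\nabla^2\Phi_h$ and~$\nabla w_h$ now follows from~\eqref{conf1}.
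\end{proof}

\subsection{The core energy}

Let~$r>0$ and~$\theta\in\Theta$. Consider smooth immersions of the closed unit disc, with smooth sections bounded by~$1$, that coincide with $(r\Co,w_\theta)$ near the boundary~$\{s=0\}$. Let~$I(r,\theta)$ be the infimum of~$F_1$ among them. Attaching a piece of cone shows that $I(r,\theta)-c_*\log r$ is non-increasing in~$r$. We define
\[
 \gamma:=\lim_{r\to\infty}\big(I(r,\theta)-c_*\log r\big)\in[-\infty,\infty).
\]
The limit does not depend on~$\theta$. If $\Theta=\pi\Z$, this follows from the symmetry $u\mapsto-u$. If $\Theta=\R$, we can change the phase along a piece of cone of conformal length~$T$, at an extra cost~$\mathrm O(1/T)$. Since $F_\eps(\Phi,u)=F_1(\Phi/\eps,u)$, any disc that ends with $(r\Co,w_\theta)$ satisfies
\begin{equation}\label{core}
 F_\eps\geq c_*\log(r/\eps)+\gamma .
\end{equation}
By Lemma~\ref{lem:smooth}, this also holds for non-degenerate~$W^{2,2}$ discs.

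\begin{prop}\label{prop:limsup}
The constant~$\gamma$ is finite, and for every $(\Phi,u,\a)\in\Ad$ we have
\[
 \limsup_{\eps\to0}\big(\inf F_\eps-2p\,c_*\abs{\log\eps}\big)\leq W(\Phi,u,\a)+2p\,\gamma .
\]
\end{prop}

\begin{proof}
Assume $W(\Phi,u,\a)<\infty$. Such triples exist, by Lemma~\ref{lem:upper} and Proposition~\ref{prop:compact}. Choose $s_h\to-\infty$ such that the blow-ups of Theorem~\ref{th:cones} converge at all the points~$a_i$, with phases~$\theta_i$. Fix a real number~$\gamma'>\gamma$. Then fix~$r$ and, for each~$i$, a competitor for $I(r,\theta_i)$ with energy at most $c_*\log r+\gamma'$.

We apply Lemma~\ref{lem:glue} on the annuli $\{\abs{s-s_h}<1\}$, keeping their outer ends. This modifies~$(\Phi,u)$ on~$M_{s_h-1}$ and changes its energy by~$\mathrm o_h(1)$. The new surface ends, near~$a_i$, with an exact cone whose boundary circle has radius $r_{i,h}:=e^{\bar\lambda_i(s_h)-\beta_*}$. For~$\eps$ small, we continue this cone down to radius~$\eps r$, and we close it with the chosen competitor, scaled by~$\eps$. The energy of the resulting sphere is at most
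\[
 F_0(M_{s_h-1})+\sum_{i=1}^{2p}\Big(c_*\log\frac{r_{i,h}}\eps+\gamma'\Big)+\mathrm o_h(1)
 =2p\,c_*\abs{\log\eps}+W(\Phi,u,\a)+2p\,\gamma'+\mathrm o_h(1).
\]
Here we used $\log r_{i,h}=\bar\lambda_i(s_h-1)+\mathrm o_h(1)$. For small~$\eps$ the area is $1+\mathrm o_h(1)$, and the potential term does not depend on~$h$ or~$\eps$. Thus, after smoothing by Lemma~\ref{lem:smooth}, a dilation makes the pair admissible at a further cost~$\mathrm o_h(1)$. We let $\eps\to0$, then $h\to\infty$, and then $\gamma'\to\gamma$. This proves the inequality. Comparing it with Proposition~\ref{prop:lower}, we see that~$\gamma>-\infty$.
\end{proof}

\subsection{Proof of Theorems~\ref{th:energy} and~\ref{th:compact}}

Let $(\Phi_\eps,u_\eps)$ satisfy~\eqref{hp}. We take a subsequence along which $F_\eps(\Phi_\eps,u_\eps)-2p\,c_*\abs{\log\eps}$ converges, to a number~$\ell$, and Proposition~\ref{prop:compact} applies. Let~$\norm\mu$ be the total mass of~$\mu$. We claim that
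\begin{equation}\label{final}
 \ell\geq W(\Phi,u,\a)+2p\,\gamma+\norm\mu .
\end{equation}

Choose $s_h\to-\infty$ as in the previous proof. For large~$h$, the annuli $A_{i,h}:=\{\abs{s-s_h}<2\}$ around~$a_i$ are far from~$Z$. Since~$\mu$ is finite, $\mu(\overline{A_{i,h}})\to0$. By Proposition~\ref{prop:compact}, we can choose $\eps_h\to0$ in our subsequence so that
\begin{gather}
 F_{\eps_h}(M_{s_h+1})\geq F_0(\Phi,u;M_{s_h+1})+\norm\mu-\mathrm o(1),\label{outer}\\
 F_{\eps_h}(A_{i,h})\leq F_0(\Phi,u;A_{i,h})+\mathrm o(1)=4c_*\beta_*+\mathrm o(1),\notag
\end{gather}
where~$F_{\eps_h}$ is evaluated at $(\Phi_{\eps_h},u_{\eps_h})$. We rescale~$\Phi_{\eps_h}$ on~$A_{i,h}$ by the same factor~$e^{-\bar\lambda_i(s_h)}$ as in Theorem~\ref{th:cones}, which turns the parameter~$\eps_h$ into $\eps_he^{-\bar\lambda_i(s_h)}$. Taking~$\eps_h$ smaller if necessary, we may assume that the rescaled immersions, their gradients, their functions~$\lambda$ and the sections converge in~$L^2(Q_2)$ to those of $(\Co,w_{\theta_i})$, up to isometries of~$\R^3$.

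By Lemma~\ref{lem:strong}, the hypotheses of Lemma~\ref{lem:glue} hold on~$Q_1$. We apply that lemma, keeping the inner end. It turns the cap $\{s<s_h+1\}$ around~$a_i$ into a disc that ends with an exact cone of radius $e^{\bar\lambda_i(s_h)+\beta_*}$, and it changes the energy by~$\mathrm o(1)$. By~\eqref{core}, the energy of $(\Phi_{\eps_h},u_{\eps_h})$ in this cap is at least
\[
 c_*\abs{\log\eps_h}+c_*\bar\lambda_i(s_h+1)+\gamma-\mathrm o(1).
\]
We sum over~$i$, add~\eqref{outer} and let~$h\to\infty$. By the definition~\eqref{W} of~$W$, we obtain~\eqref{final}. This proves~\eqref{liminf}, and hence the first part of Theorem~\ref{th:compact}.

Assume now that $F_\eps(\Phi_\eps,u_\eps)-\inf F_\eps\to0$. Such pairs exist along any sequence~$\eps\to0$, and they satisfy~\eqref{hp} by Lemma~\ref{lem:upper}. Combining~\eqref{final} with Proposition~\ref{prop:limsup}, we get
\[
 W(\Phi,u,\a)+2p\,\gamma+\norm\mu\leq\ell\leq\inf_{\Ad}W+2p\,\gamma .
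\]
Therefore $(\Phi,u,\a)$ minimizes~$W$, $\ell=\min_\Ad W+2p\,\gamma$, and~$\mu=0$. In particular~$Z$ is empty, and the convergence is strong by Lemma~\ref{lem:strong}. This completes the proof of Theorem~\ref{th:compact}. The value of~$\ell$ does not depend on the subsequence, so Theorem~\ref{th:energy} follows as well.\qed

\begin{thebibliography}{99}

\bibitem{BBH} F.~Bethuel, H.~Brezis and F.~H\'elein, \emph{Ginzburg-Landau vortices}, Birkh\"auser, Boston, 1994.

\bibitem{CS1} G.~Canevari and A.~Segatti, \emph{Dynamics of Ginzburg-Landau vortices for vector fields on surfaces}, arXiv:2108.01321.

\bibitem{CS2} G.~Canevari and A.~Segatti, \emph{Motion of vortices for the extrinsic Ginzburg-Landau flow for vector fields on surfaces}, arXiv:2112.15080.

\bibitem{DN} M.~W. Deem and D.~R. Nelson, \emph{Free energies of isolated 5- and 7-fold disclinations in hexatic membranes}, arXiv:cond-mat/9512079.

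\bibitem{FK} J.~R. Frank and M.~Kardar, \emph{Defects in nematic membranes can buckle into pseudospheres}, Phys. Rev. E \textbf{77} (2008), 041705.

\bibitem{Helein} F.~H\'elein, \emph{Harmonic maps, conservation laws and moving frames}, 2nd ed., Cambridge University Press, 2002.

\bibitem{Hersch} J.~Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A \textbf{270} (1970), 1645--1648.

\bibitem{IJ} R.~Ignat and R.~L. Jerrard, \emph{Renormalized energy between vortices in some Ginzburg-Landau models on 2-dimensional Riemannian manifolds}, Arch. Ration. Mech. Anal. \textbf{239} (2021), 1577--1666.

\bibitem{Jerrard} R.~L. Jerrard, \emph{Lower bounds for generalized Ginzburg-Landau functionals}, SIAM J. Math. Anal. \textbf{30} (1999), 721--746.

\bibitem{KMP1} R.~Kupferman, C.~Maor and D.~Padilla-Garza, \emph{The Willmore energy and curvature concentration}, arXiv:2511.18982.

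\bibitem{KMP2} R.~Kupferman, C.~Maor and D.~Padilla-Garza, \emph{Energy scaling laws for thin elastic sheets with topological defects}, arXiv:2608.23134.

\bibitem{KL} E.~Kuwert and Y.~Li, \emph{$W^{2,2}$-conformal immersions of a closed Riemann surface into~$\R^n$}, Comm. Anal. Geom. \textbf{20} (2012), 313--340.

\bibitem{LP} T.~C. Lubensky and J.~Prost, \emph{Orientational order and vesicle shape}, J. Phys. II France \textbf{2} (1992), 371--382.

\bibitem{Maggi} F.~Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem{MR} A.~Mondino and T.~Rivi\`ere, \emph{A frame energy for immersed tori and applications to regular homotopy classes}, arXiv:1307.6884.

\bibitem{MS} S.~M\"uller and V.~\v{S}ver\'ak, \emph{On surfaces of finite total curvature}, J. Differential Geom. \textbf{42} (1995), 229--258.

\bibitem{Olb} H.~Olbermann, \emph{Energy scaling law for a single disclination in a thin elastic sheet}, Arch. Ration. Mech. Anal. \textbf{224} (2017), 985--1019.

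\bibitem{PL} J.-M. Park and T.~C. Lubensky, \emph{Disclination asymmetry in deformable hexatic membranes and the Kosterlitz-Thouless transitions}, arXiv:cond-mat/9512113.

\bibitem{Sandier} E.~Sandier, \emph{Lower bounds for the energy of unit vector fields and applications}, J. Funct. Anal. \textbf{152} (1998), 379--403.

\bibitem{SU} R.~Schoen and K.~Uhlenbeck, \emph{Boundary regularity and the Dirichlet problem for harmonic maps}, J. Differential Geom. \textbf{18} (1983), 253--268.

\bibitem{SN} H.~S. Seung and D.~R. Nelson, \emph{Defects in flexible membranes with crystalline order}, Phys. Rev. A \textbf{38} (1988), 1005--1018.

\bibitem{Simon} L.~Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. \textbf{1} (1993), 281--326.

\bibitem{Tam} I.~Tamanini, \emph{Boundaries of Caccioppoli sets with H\"older-continuous normal vector}, J. Reine Angew. Math. \textbf{334} (1982), 27--39.

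\bibitem{Weiner} J.~L. Weiner, \emph{A generalization of the isoperimetric inequality on the 2-sphere}, Indiana Univ. Math. J. \textbf{24} (1974), 243--248.

\bibitem{Xing} X.~Xing, H.~Shin, M.~J. Bowick, Z.~Yao, L.~Jia and M.-H. Li, \emph{Morphology of nematic and smectic vesicles}, Proc. Natl. Acad. Sci. USA \textbf{109} (2012), 5202--5206.

\end{thebibliography}

\end{document}
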